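\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fL}{\mathfrak L}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}

\title{Euler Hydrodynamics of Interacting $1d$ Fermi Systems\\ at Zero Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

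\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger dynamics of spinless fermions on a ring of length $L$, driven by an external potential of order one that varies on space and time scales of order $L$. The particles interact through a smooth pair potential of finite range. The interaction is weak but independent of $L$, and no integrability is assumed. Starting from a ground state, we prove that the densities of mass, momentum and energy converge as $L\to\infty$ to the solution of the nonlinear isentropic Euler equations, with the exact ground state pressure of the interacting gas. This holds as long as the solution is smooth and its density stays in a prescribed range. No ergodic hypothesis, noise or velocity cutoff is used. The equations are closed by an inequality that bounds the time-averaged excess stress linearly by the excess energy. We deduce it, through a Harnack inequality, from a renormalization group bound on the imaginary time evolution at complex interaction.
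\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Large scale dynamics of interacting systems.} Consider spinless fermions on the ring $\R/L\Z$, at positive density, with Hamiltonian
\begin{equation}\label{eq:H}
\cH=\sum_j\frac{p_j^2}{2}+\lambda\sum_{i<j}w(x_i-x_j),\qquad p_j=-i\partial_{x_j}.
\end{equation}
We drive the gas with a slowly varying potential. In terms of the macroscopic time $t$, the density matrix evolves by
\begin{equation}\label{eq:dyn}
i\partial_t\Gamma(t)=L\Big[\cH+\sum_j\Phi(t,x_j/L),\,\Gamma(t)\Big].
\end{equation}
If $\Gamma(0)$ is a ground state, the density $\rho$ and the velocity $u$ at the macroscopic point $y=x/L$ are expected to obey the isentropic Euler equations
\begin{equation}\label{eq:euler}
\partial_t\rho+\partial_y(\rho u)=0,\qquad \partial_t(\rho u)+\partial_y\big(\rho u^2+P(\rho)\big)=-\rho\,\partial_y\Phi ,
\end{equation}
where $P$ is the ground state pressure. Two lines of research bear on this problem.

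The first is response theory for gapless systems. Porta, Scola and Singh \cite{PSS}, building on \cite{GLMP,PS}, proved that the Kubo formula is asymptotically exact for weakly interacting $1d$ lattice fermions in the Euler scaling of space and time. The amplitude of their perturbation vanishes like its inverse wavelength, so that it displaces a bounded number of particles. They ask how such results connect with the derivation of hydrodynamic equations. In \eqref{eq:dyn} a positive fraction of the particles moves over a distance of order $L$, and the response is not linear.

The second is the derivation of fluid equations from Hamiltonian dynamics, which goes back to Morrey \cite{Mor}; see \cite{PuS} for a recent review. Olla, Varadhan and Yau \cite{OVY} obtained the Euler equations for classical particles with a weak noise. Nachtergaele and Yau \cite{NY} obtained them for fermions under several unproven assumptions, among them an ergodic hypothesis and a bound on high momenta along the evolution. Unconditional results are available in mean field, semiclassical or dilute limits \cite{GP,CSWZ,CSZ,DHM}, and for solvable dynamics such as harmonic chains, hard rods and the Toda lattice \cite{HH,BDS,AN}. We are not aware of an earlier derivation of nonlinear Euler equations for a noiseless system at positive density with a generic, unscaled interaction.

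\paragraph{Results of this work.} We give such a derivation for \eqref{eq:H} at zero temperature. Fix an even $w\in C_c^\infty(\R)$ and a range of densities, and let $|\lambda|$ be small. The smallness condition does not depend on $L$, on $\Phi$ or on the time interval. Theorem \ref{thm:main} states that the quantum evolution follows every smooth solution of \eqref{eq:euler} whose density stays in the given range. The pressure is that of the interacting gas, to all orders in $\lambda$. The result is also stable: an initial excess of energy per unit length grows at most exponentially in macroscopic time.

\paragraph{Aspects of the proof.} We use the relative energy method of Dafermos \cite{Daf}, in the modulated form introduced by Brenier \cite{Bre}. It is the zero temperature counterpart of the relative entropy method of \cite{OVY,NY}. It closes if the deviation of the stress from its ground state value is bounded \emph{linearly} by the excess energy. The variational principle alone gives the square root of the excess energy, which is not enough. One has to average in time, and this is where ergodicity is normally invoked.

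We use analyticity instead. The following heuristic explains why. Let $K(\xi)$ be an analytic family of Hamiltonians with ground state energy zero, and suppose that $e^{-sK(\xi)}$ does not grow with $s$ for \emph{complex} $|\xi|\le1$. An analytic eigenvalue $E(\xi)$ then has nonnegative real part, and Harnack's inequality gives $|E'(0)|\le2E(0)$. If $\xi$ generates dilations, $E'(0)$ is the excess stress. Lemma \ref{lem:harnack} turns this into an operator inequality for averages over a finite time, which is insensitive to level crossings. Its proof is close in spirit to Stein's interpolation of semigroups \cite{Ste}. The idea of controlling a slow real time evolution by Euclidean estimates comes from \cite{GLMP,PS,PSS}, but we make no expansion in the external potential.

The bound at complex $\xi$ concerns the homogeneous gas only. We prove it with the fermionic renormalization group (RG), first applied to this model in \cite{BGPS}. We need complex couplings and an operator norm, so we give the construction, in a Banach space form similar to that of \cite{GMR}. The one deep result that we import is the boundedness of the flow of the reference model, due to Benfatto and Mastropietro \cite{BM}. Finally, a Lieb--Robinson argument localizes the stress inequality to macroscopic cells. It requires only a bound on the total energy.

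\paragraph{Perspectives.} Weak coupling enters only through Proposition \ref{prop:stab}, and it would be interesting to prove that bound at strong coupling. We work in the continuum because \eqref{eq:euler} relies on the conservation of momentum, which lattice models lack. We do not treat shocks, vacuum regions, higher dimensions, or the full Euler system at positive temperature.

\paragraph{Structure of the paper.} Section \ref{sec:model} contains the definitions and the main result. In Section \ref{sec:real} we state the bound at complex couplings and derive the stress inequality from it. The bound is proved in Sections \ref{sec:RG} and \ref{sec:ref}. Section \ref{sec:final} contains the relative energy argument, and Appendix \ref{app:loc} the locality estimates for the real time dynamics.

\section{Continuum fermions}\label{sec:model}

\subsection{Hamiltonian and ground state}

We work on the fermionic Fock space over $L^2(\R/L\Z)$, with number operator $\cN$ and kinetic energy $\cT=\sum_jp_j^2/2$. For an even bounded function $v$ supported in a fixed interval $[-r,r]$, set
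\[
\cV[v]=\sum_{i<j}v(x_i-x_j),\qquad \cH[v]=\cT+\cV[v].
\]
Thus $\cH=\cH[\lambda w]$. The grand canonical ground state energy and pressure are
\begin{equation}\label{eq:Pi}
E_L(\mu)=\inf\operatorname{spec}(\cH-\mu\cN),\qquad \Pi(\mu)=-\lim_{L\to\infty}E_L(\mu)/L .
\end{equation}
Where $\Pi$ is smooth with $\Pi''>0$, we denote by $\mu(\rho)$ the inverse of $\Pi'$, and we set $P(\rho)=\Pi(\mu(\rho))$. Then $P'(\rho)=\rho\mu'(\rho)$.

\begin{definition}
A density matrix is \emph{admissible}, with constant $A$, if it commutes with $\cN$, is supported on $\{\cN\le AL\}$, and satisfies $\langle\cT\rangle\le AL$.
\end{definition}

Throughout, $A$ is arbitrary but independent of $L$. Error terms are uniform over the admissible states with a given constant.

Split the ring into intervals $\Delta$ of length between $1$ and $2$, and let $n_\Delta$ count the particles in $\Delta$. We have
\begin{equation}\label{eq:pauli}
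\sum_\Delta n_\Delta^3\le C(\cT+\cN),\qquad |\cV[v]|\le C\|v\|_\infty\sum_\Delta n_\Delta^2,\qquad \Big(\sum_\Delta n_\Delta^2\Big)^2\le\cN\sum_\Delta n_\Delta^3 .
\end{equation}
The first bound follows from Neumann bracketing and the Pauli principle. We shall use the following consequences without further comment.
\begin{itemize}
\item[(i)] $|\cV[v]|\le\delta\cT+C_\delta\cN$ for every $\delta>0$, and $\cN^3\le CL^2(\cT+\cN)$. Hence ground states with a definite particle number are admissible. Also, $L^{-1}\inf\operatorname{spec}(\cH[v]-\mu\cN)$ is locally Lipschitz in real $(v,\mu)$, uniformly in $L$.
\item[(ii)] In an admissible state, $L^{-1}\sum_\Delta n_\Delta^2$ has bounded second moment. By H\"older's inequality, any $o(L)$ intervals contribute $o(L)$ to $\langle\sum_\Delta n_\Delta^2\rangle$.
\end{itemize}

\subsection{Dynamics and conservation laws}

Let $\T=\R/\Z$. For a bounded function $f$ on $\T$, define the quadratic forms
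\begin{align*}
n(f)&=\sum_jf(x_j/L), & j(f)&=\frac12\sum_j\{p_j,f(x_j/L)\},\\
\cV[v](f)&=\frac12\sum_{i\ne j}f(x_i/L)v(x_i-x_j), & e(f)&=\frac12\sum_jp_jf(x_j/L)p_j+\cV[\lambda w](f).
\end{align*}
Here $n$, $j$ and $e$ are the densities of mass, momentum and energy. We also set
\[
\cQ(f)=\cV[\lambda\tilde w](f),\qquad \tilde w(x)=-2w(x)-xw'(x),\qquad \tau_s(\mathcal O)=e^{is\cH}\mathcal Oe^{-is\cH}.
\]

Let $\Phi\in C^\infty(\R\times\T)$ be real, let $\Gamma(t)$ solve \eqref{eq:dyn} with $\Gamma(0)$ admissible, and write $\langle\cdot\rangle_t$ for its expectation. For smooth $f$, a computation of commutators gives
\begin{equation}\label{eq:cons}
\begin{gathered}
\frac{d}{dt}\langle n(f)\rangle_t=\langle j(f')\rangle_t,\qquad \frac{d}{dt}\langle\cH\rangle_t=-\langle j(\partial_y\Phi)\rangle_t,\\
\frac{d}{dt}\langle j(f)\rangle_t=\big\langle 2e(f')+\cQ(f')-n(f\partial_y\Phi)\big\rangle_t+O(1).
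\end{gathered}
\end{equation}
By the energy balance and Gronwall's lemma, $\Gamma(t)$ stays admissible on bounded time intervals. The error in the last line consists of $-n(f''')/4L^2$ and of the Taylor remainder of $f(x_i/L)-f(x_j/L)$, which contributes $O(L^{-1}\sum n_\Delta^2)$. Thus $2e+\cQ$ is the stress.

For profiles $\rho,u$ on $\T$, the \emph{relative energy} is
\begin{equation}\label{eq:K}
\cK_{\rho,u}(f)=e(f)-j(uf)+n\Big(\big(\tfrac12u^2-\mu(\rho)\big)f\Big)+L\int_\T P(\rho)f,\qquad \cK_{\rho,u}=\cK_{\rho,u}(1).
\end{equation}

\subsection{Main result}

\begin{theorem}[Main result]\label{thm:main}
Let $w\in C_c^\infty(\R)$ be real and even, and let $0<\rho_-<\rho_+$. There exist $\bar\lambda,C_0>0$ such that the following holds for all real $|\lambda|<\bar\lambda$.

\medskip
\noindent\underline{\emph{Equation of state.}} There is an open interval on which the limit \eqref{eq:Pi} exists, is smooth and satisfies $\Pi''>0$, and whose image under $\Pi'$ contains $[\rho_-,\rho_+]$.

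\medskip
\noindent\underline{\emph{Stability of the Euler flow.}} Let $(\rho_t,u_t)$ be a smooth solution of \eqref{eq:euler} on $[0,t_*]\times\T$, with $\rho_-<\rho_t<\rho_+$. Let $\Gamma(0)$ be admissible, and set $\cE_L(t)=L^{-1}\langle\cK_{\rho_t,u_t}\rangle_t$. Then, as $L\to\infty$, uniformly in $t\in[0,t_*]$,
\begin{equation}\label{eq:gron}
-o(1)\le\cE_L(t)\le e^{C_0\|\partial_yu\|_\infty t}\,\cE_L(0)+o(1).
\end{equation}

\noindent\underline{\emph{Validity of the Euler equations.}} Suppose that $\cE_L(0)\to0$. This is the case if $\Gamma(0)$ is a ground state of $\cK_{\rho_0,u_0}$ with a definite particle number. Then, for all $f\in C^\infty(\T)$, uniformly in $t\in[0,t_*]$,
\begin{equation}\label{eq:conv}
\begin{gathered}
\frac{\langle n(f)\rangle_t}{L}\to\int_\T f\rho_t,\qquad \frac{\langle j(f)\rangle_t}{L}\to\int_\T f\rho_tu_t,\\
\frac{\langle e(f)\rangle_t}{L}\to\int_\T f\Big(\frac12\rho_tu_t^2+\rho_t\mu(\rho_t)-P(\rho_t)\Big).
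\end{gathered}
\end{equation}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] For $u_0=0$, the operator $\cK_{\rho_0,0}$ is, up to a constant, the grand canonical Hamiltonian in the potential $-\mu(\rho_0(x/L))$. The theorem therefore covers a homogeneous ground state exposed to $\Phi$, as well as a sudden change of a slowly varying potential.
\item[(ii)] Let $\rho_0=\bar\rho$ be constant, $u_0=0$ and $\Phi=\delta\Phi_1$. For small $\delta$ the smooth solution exists on $[0,t_*]$, and $\rho=\bar\rho+\delta\rho^{(1)}+O(\delta^2)$ with
\[
\big(\partial_t^2-P'(\bar\rho)\partial_y^2\big)\rho^{(1)}=\bar\rho\,\partial_y^2\Phi_1 .
\]
This is the acoustic form of the response found in \cite{PSS} for two Fermi points. Here it holds with the amplitude sent to zero \emph{after} the hydrodynamic limit.
\item[(iii)] There is no assumption on the sign of $\lambda w$.
\end{itemize}
\end{remark}

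\section{From imaginary to real times}\label{sec:real}

\subsection{Stability at complex couplings}

Let $\mathcal W$ be the Banach space of even, complex valued $C^2$ functions supported in $[-r,r]$. The next proposition is stated in units in which the Fermi momentum is $1$. It is proved in Section \ref{sec:proofstab}.

\begin{proposition}[Stability at complex couplings]\label{prop:stab}
There are an open ball $\mathcal U\subset\mathcal W$ centred at $0$ and bounded analytic functions $z,\mu_*,\Pi_*$ on $\mathcal U$ with the following properties. They are real for real $v$, they equal $1,\frac12,\frac1{3\pi}$ at $v=0$, and $|z-1|<\frac14$. Set
\[
K_*(v)=z(v)\big(\cH[v]-\mu_*(v)\cN+L\Pi_*(v)\big),\qquad\beta=L^{1/24}.
\]
As $L\to\infty$ along $\pi(2\mathbb N+1)$, uniformly for $v$ in compact subsets of $\mathcal U$:
\begin{itemize}
\item[(a)] for every $A$, the norm of $e^{-\beta K_*(v)}$ on $\{\cN\le AL\}$ is at most $e^{o(\beta L)}$;
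\item[(b)] if $v$ is real, $\inf\operatorname{spec}K_*(v)=o(L)$.
\end{itemize}
\end{proposition}

The equation of state follows by scaling. For $k\in[\pi\rho_-/2,2\pi\rho_+]$ set
\[
v_k=\lambda k^{-2}w(\cdot/k),\qquad\tilde v_k=\lambda k^{-2}\tilde w(\cdot/k).
\]
We choose $r$ large and then $\bar\lambda$ small, so that $v_k+\xi\tilde v_k\in\mathcal U$ for all these $k$ and all $|\xi|\le2$. The dilation $x\mapsto kx$ turns $\cH$ into $k^2\cH[v_k]$ on a ring of length $kL$. For general $L$ we use $k_L\to k$ with $k_LL\in\pi(2\mathbb N+1)$. By (b) and the Lipschitz bound, the limit \eqref{eq:Pi} exists along the curve
\begin{equation}\label{eq:eos}
\mu=k^2\mu_*(v_k),\qquad\Pi=k^3\Pi_*(v_k).
\end{equation}
These functions of $k$ are smooth, and they tend to $k^2/2$ and $k^3/3\pi$ in $C^2$ as $\lambda\to0$. This proves the first part of Theorem \ref{thm:main}.

\subsection{A Harnack inequality for time averages}

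\begin{lemma}\label{lem:harnack}
Let $\cT\ge0$ be self-adjoint, and let $K(\xi)=z(\xi)\cT+B(\xi)$. Assume that the scalar $z$ and the bounded operator $B$ are analytic near the closed unit disc, that $|z-1|<\frac14$, and that for real $\xi$ they are real and self-adjoint, respectively. Suppose that
\[
\|e^{-sK(\xi)}\|\le e^b\qquad\text{for all }s\ge0\text{ and }|\xi|=1 .
\]
Then, with $K=K(0)$, for every $T>0$ and in the sense of forms,
\begin{equation}\label{eq:harnack}
\pm\frac1T\int_0^Te^{isK}K'(0)e^{-isK}\,ds\le2K+\frac{4b}{\pi T}.
\end{equation}
\end{lemma}

\begin{proof}
The function $m(\xi)=(1+\xi)/(1-\xi)$ maps the upper half disc onto the first quadrant. It sends the diameter to the positive real axis and the arc to the positive imaginary axis. The bounded harmonic function $\arg(mz)$ vanishes on the diameter and lies in $(\pi/4,3\pi/4)$ on the arc. Hence $\operatorname{Im}(mz)>0$ inside. Set
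\[
F(\xi)=\exp\big(iTm(\xi)K(\xi)\big).
\]
By the Dyson series in $B$, the function $F$ is analytic in the half disc and strongly continuous up to the boundary away from $\xi=1$. Moreover $\|F\|\le e^{C|m|}$. On the diameter $F$ is unitary, and on the arc $\|F\|\le e^b$. The Phragm\'en--Lindel\"of principle in the quadrant, applied to matrix elements, gives $\log\|F\|\le(2b/\pi)\arg m$. In particular,
\begin{equation}\label{eq:PL}
\|F(i\eta)\|\le e^{4b\eta/\pi},\qquad0<\eta<1 .
\end{equation}
Let $G=(mK)'(0)=2K+K'(0)$. For a unit vector $\psi$ in the domain of $\cT$, Duhamel's formula gives
\[
\langle F(0)\psi,F(i\eta)\psi\rangle=1-\eta\int_0^T\langle e^{isK}\psi,Ge^{isK}\psi\rangle\,ds+o(\eta).
\]
By \eqref{eq:PL}, the integral is at least $-4b/\pi$. Replacing $\psi$ by $e^{-iTK}\psi$ yields \eqref{eq:harnack} with the lower sign. For the upper sign, replace $\xi$ by $-\xi$.
\end{proof}

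\subsection{The time-averaged stress}

From now on $T=L^{1/12}$. Define
\begin{equation}\label{eq:R}
\cR_\rho(f)=\frac1T\int_0^T\tau_s(\cQ(f))\,ds+n\big((2\mu(\rho)-P'(\rho))f\big)+L\int_\T\big(\rho P'(\rho)-3P(\rho)\big)f .
\end{equation}
The following inequality takes the place of the ergodic hypothesis.

\begin{proposition}[Stress inequality]\label{prop:stress}
There is $C_1$, depending only on $w$ and $\rho_\pm$, with the following property. Fix constants $\rho\in[\rho_-,\rho_+]$ and $u\in\R$, an integer $J\ge1$, and an arc $I\subset\T$ of length $1/J$. In every admissible state,
\begin{equation}\label{eq:stress}
|\langle\cR_\rho(1_I)\rangle|\le C_1\langle\cK_{\rho,u}(1_I)\rangle+o(L).
\end{equation}
In particular, $\langle\cK_{\rho,u}(1_I)\rangle\ge-o(L)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the whole ring.} Let $I=\T$ and $u=0$. Choose $k$ so that $\mu(\rho)$ is given by \eqref{eq:eos}, and rescale by $k_L$. On the subspace with at most $AL$ particles consider
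\[
K(\xi)=K_*(v_{k_L}+\xi\tilde v_{k_L})+\delta_LL .
\]
By Proposition \ref{prop:stab}(a), we can choose $\delta_L\to0$ so that $\|e^{-\beta K(\xi)}\|\le1$ for $|\xi|\le1$. Also $\operatorname{Re}K(\xi)\ge-CL$, by \eqref{eq:pauli}. The semigroup property then gives the hypothesis of Lemma \ref{lem:harnack}, with $b=C\beta L=o(TL)$. With primes denoting $\xi$-derivatives at $0$,
\[
K'(0)=\frac{z'}{z}K_*(v_{k_L})+z\big(\cV[\tilde v_{k_L}]-\mu_*'\cN+k_LL\Pi_*'\big).
\]
All terms except $\cV[\tilde v_{k_L}]$ commute with $K(0)$. Apply the lemma with the time $k_L^2T/z$ and undo the scaling. We obtain numbers $c_1,c_2$, depending on $\rho$ but not on $L$, such that
\begin{equation}\label{eq:c12}
\Big|\Big\langle\frac1T\int_0^T\tau_s(\cQ(1))\,ds-c_1\cN-c_2L\Big\rangle\Big|\le C_1\langle\cK_{\rho,0}\rangle+o(L).
\end{equation}

To identify $c_1$ and $c_2$, take a ground state of $\cH-\mu(\tilde\rho)\cN$, with $\tilde\rho$ near $\rho$. Since $E_L$ is concave and $\Pi$ is differentiable,
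\[
\langle\cN\rangle/L\to\tilde\rho,\qquad\langle\cH\rangle/L\to\tilde\rho\mu(\tilde\rho)-P(\tilde\rho).
\]
Dilating this state to the ring of length $(1+\delta)L$ gives
\[
E_{(1+\delta)L}(\mu(\tilde\rho))\le E_L(\mu(\tilde\rho))-\delta\langle2\cH+\cQ(1)\rangle+C\delta^2L .
\]
Let $L\to\infty$ and then $\delta\to0^\pm$. This yields the virial theorem $\langle2\cH+\cQ(1)\rangle/L\to P(\tilde\rho)$. Therefore
\[
\langle\cQ(1)\rangle/L\to3P(\tilde\rho)-2\tilde\rho\mu(\tilde\rho),
\]
while $\lim\langle\cK_{\rho,0}\rangle/L=O((\tilde\rho-\rho)^2)$. By \eqref{eq:c12}, $c_1\tilde\rho+c_2$ is the tangent at $\rho$ to the function just displayed. Hence $c_1=P'-2\mu$ and $c_2=3P-\rho P'$, which proves \eqref{eq:stress} in this case.

For general $u$, conjugate with the boost $e^{iu_L\sum x_j}$, where $u_L\in(2\pi/L)\Z$ tends to $u$. The boost leaves $\tau_s(\cQ(1))$ unchanged, because $\cQ(1)$ commutes with boosts and translations.

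\emph{Step 2: localization.} Let $\ell=L^{19/20}$. Choose a smooth function $0\le\phi\le1$ supported in the arc $LI$, at distance at least $r$ from its ends; we may assume $\operatorname{supp}w\subset[-r,r]$. We require $\phi=1$ at distance at least $\ell$ from the ends, and $|\phi''|\le C\ell^{-2}$.

Let $\Gamma$ be admissible. Second quantize the isometry $\psi\mapsto(\phi\psi,\sqrt{1-\phi^2}\psi)$ and trace out the second component. This gives a state $\Gamma_\phi$ on $LI$, whose reduced density matrices are those of $\Gamma$ multiplied by $\phi$ in each variable; see \cite{Lew}. Let $\tilde\Gamma$ be the product of $J$ translates of $\Gamma_\phi$ that tile the ring. It is admissible, with a constant depending on $A$ and $J$. Different copies do not interact. Using
\[
\phi(p-u)^2\phi=(p-u)\phi^2(p-u)-\phi\phi'',\qquad\phi^2\le1_{LI},
\]
and consequence (ii) of \eqref{eq:pauli}, we find
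\begin{equation}\label{eq:tile}
\langle\cK_{\rho,u}\rangle_{\tilde\Gamma}\le J\langle\cK_{\rho,u}(1_I)\rangle_\Gamma+o(L),\qquad\langle\cN\rangle_{\tilde\Gamma}=J\langle n(1_I)\rangle_\Gamma+o(L).
\end{equation}

Next, let $f(\cdot/L)$ be a smooth cutoff of $LI$ that vanishes within distance $2\ell$ of the ends and equals $1$ beyond distance $3\ell$. In any admissible state, the expectation of $\tau_s(\cQ(1_I-f))$ is $o(L)$. The states $\Gamma$ and $\tilde\Gamma$ agree on the observables localized in $\{\phi=1\}$. By Lemma \ref{lem:LR} and the periodicity of $\tilde\Gamma$,
\[
\langle\tau_s(\cQ(1))\rangle_{\tilde\Gamma}=J\langle\tau_s(\cQ(1_I))\rangle_\Gamma+o(L),\qquad0\le s\le T.
\]
Now apply Step 1 to $\tilde\Gamma$ and divide by $J$.
\end{proof}

\section{RG analysis of the Fermi gas}\label{sec:RG}

In this section and the next, $L\in\pi(2\mathbb N+1)$, and $\beta$ is any number with $|\beta-L^{1/24}|\le1$. Space-time points and momenta are written $x=(x_0,x_1)$ and $k=(k_0,k_1)$. The complex parameters $z,\mu$ are free for the moment. They satisfy
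\[
|z-1|<\tfrac1{10},\qquad|a|<\tfrac1{10},\qquad a:=z(\tfrac12-\mu)/\varepsilon ,
\]
where $0<\varepsilon<\frac1{10}$ will be fixed in Section \ref{sec:counter}.

\subsection{Grassmann integral representation}

Let $a_q$ annihilate the normalized plane wave of momentum $q$. For $N\le AL$ and $\vartheta\in[0,2\pi]$, consider
\begin{equation}\label{eq:G}
G=\Tr\Big[e^{i\vartheta\cN}e^{-\beta z(\cH[v]-\mu\cN)}a^*_{q_1'}\cdots a^*_{q_N'}a_{q_N}\cdots a_{q_1}\Big].
\end{equation}
By \eqref{eq:pauli}, $G$ is entire in $v$. Put $E(k_1)=z(k_1^2/2-\mu)$ and $Z_0=\prod_{k_1}(1+e^{i\vartheta}e^{-\beta E(k_1)})$. If $Z_0\ne0$, Wick's rule gives the following identity between Taylor series in $v$. The number $\pm L^{-7N}G$ is the coefficient of $\prod_i\eta_i^+\eta_i^-$ in
\begin{equation}\label{eq:grass}
\mathcal G=Z_0\int P_g(d\psi)\,e^{-V^{\rm bare}(\psi)+(\varphi^+,\psi^-)+(\psi^+,\varphi^-)}.
\end{equation}
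Here the fields live on the torus of sides $\beta,L$, and the antiperiodic boundary condition in time is twisted by $\vartheta$. The propagator is $\hat g(k)=(-ik_0+E(k_1))^{-1}$, evaluated at $x_0=0^-$ for equal times. The interaction is
\[
V^{\rm bare}(\psi)=\frac z2\int dx\,dx'\,\delta(x_0-x_0')v(x_1-x_1')\,\psi^+_x\psi^+_{x'}\psi^-_{x'}\psi^-_x .
\]
The sources are built from $2N$ Grassmann generators $\eta_i^\pm$:
\[
\varphi^+_x=L^{-4}\delta(x_0)\sum_i\eta_i^+e^{-iq_ix_1},\qquad\varphi^-_x=L^{-4}\delta(x_0)\sum_i\eta_i^-e^{iq_i'x_1}.
\]
The algebra generated by the $\eta_i^\pm$ carries the $\ell^1$ norm of the coefficients.

\paragraph{Norms.} An \emph{interaction} is an even series $V=\sum_mV_m$, where $V_m$ has degree $m$ in $\psi$ and its kernel is an antisymmetric measure. On $\R^2$, multiply $|V_m|$ by $(1+\operatorname{diam}\{x^1,\dots,x^m\})^2$ and integrate out all points but one. Let $\|V_m\|$ be the supremum of the resulting density. For $m=0$ we take the modulus of the constant per unit volume. Set
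\[
\|V\|_R=\sum_mR^m\|V_m\|.
\]
On a torus we omit the weight, and we allow the kernels to take values in the algebra of the $\eta_i^\pm$. Our interactions on $\R^2$ are translation invariant up to phases compatible with the boundary conditions. They can therefore be periodized, and periodization does not increase the norm.

The effective interaction produced by a propagator $g$ is
\begin{equation}\label{eq:eff}
-\log\int P_g(d\psi')e^{-V(\psi+\psi')}=\sum_{n\ge1}\frac{(-1)^{n-1}}{n!}\,\mathbb E_g(\underbrace{V;\dots;V}_{n}),
\end{equation}
where $\mathbb E_g(\cdot\,;\dots;\cdot)$ is the truncated expectation.

\begin{lemma}[Single scale integration]\label{lem:step}
Suppose that $(2\pi)^{-2}\int|\hat g|\le\kappa^2$ and $\int(1+|x|)^2|g|\le\alpha$. On a torus, replace the first integral by the Riemann sum and omit the weight in the second. Then, with $c$ universal,
\begin{equation}\label{eq:BBF}
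\begin{gathered}
\|\mathbb E_gV\|_R\le\|V\|_{R+\kappa},\\
\|\mathbb E_g(V^1;\dots;V^n)\|_R\le n!\Big(\frac{c\alpha}{\kappa^2}\Big)^{n-1}\prod_i\|V^i\|_{R+3\kappa}.
\end{gathered}
\end{equation}
Hence \eqref{eq:eff} is analytic and Lipschitz on a small ball. If $g$ is a Schwartz function, then for fixed $V$ in this ball \eqref{eq:eff} commutes with periodization, up to an error whose norm vanishes as both sides of the torus tend to infinity, uniformly in $\vartheta$.
\end{lemma}

\begin{proof}
We use the Battle--Brydges--Federbush formula and the Gram--Hadamard inequality \cite{Les,GM,SW}. They express a truncated expectation of $n$ monomials as a sum over spanning trees. Each term is the product of the propagators on the tree, times a factor bounded by $\kappa$ for each remaining contracted leg. The weight is submultiplicative along the tree. There are $(n-2)!/\prod(d_i-1)!$ trees with degrees $d_i$, and $\sum d_i=2(n-1)$. A vertex with $m$ legs thus contributes at most
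\[
\sum_dd\binom md\kappa^d(R+\kappa)^{m-d}\le(R+3\kappa)^m .
\]
This proves \eqref{eq:BBF}.

For the last claim, by \eqref{eq:BBF} it suffices to consider a fixed $n$ and finitely many kernels of bounded diameter. We then have finitely many connected graphs. They are continuous in $g$ for the Schwartz topology, uniformly in the torus, so we may take $g$ compactly supported. In that case the error is zero on large tori.
\end{proof}

\subsection{Integration of the ultraviolet degrees of freedom}

Fix smooth radial functions $0\le\chi,\tilde\chi\le1$ on $\R^2$. We require $\chi=1$ for $|k|\le1$ and $\chi=0$ for $|k|\ge2$, while $\tilde\chi=1$ for $|k|\le2$ and $\tilde\chi=0$ for $|k|\ge3$. For $\omega=\pm$ let $D_\omega(k)=-ik_0+\omega k_1$. Then
\[
-ik_0+E(\omega+k_1)=D_\omega(k)+r_\omega(k),\qquad r_\omega(k)=\varepsilon a+(z-1)\omega k_1+\tfrac12zk_1^2 .
\]
Let $h$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. We write $g=g_{\rm uv}+g_{\rm mid}+g_{\rm ir}$, where, with $\chi_\varepsilon=\chi(\cdot/\varepsilon)$,
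\begin{gather*}
g_{\rm uv}=\sum_{j\ge0}g_j,\qquad g_j(x_0,k_1)=\big[h(4^jx_0)-h(4^{j+1}x_0)\big]e^{-x_0E(k_1)},\\
\hat g_{\rm ir}(k)=\sum_\omega\frac{\chi_\varepsilon}{D_\omega+\chi_\varepsilon r_\omega}(k_0,k_1-\omega).
\end{gather*}
The remainder $\hat g_{\rm mid}$ is a Schwartz function, analytic in $(a,z)$. Indeed, $(-ik_0+E)(\hat g-\hat g_{\rm uv})$ is the Fourier transform of $-h'(x_0)e^{-x_0E}$. Moreover, all zeros of the denominators lie in the two open discs of radius $\varepsilon$ around $(0,\pm1)$, where $\hat g=\hat g_{\rm ir}$.

We define \eqref{eq:grass} by keeping only $j\le N_0$ and letting $N_0\to\infty$. Each Feynman graph converges in this limit, by dominated convergence. In fact, at fixed $\beta,L$ the propagator at time $x_0\in(0,\beta]$ is bounded by $Ce^{-x_0k_1^2/4}$, uniformly in $N_0$. These times add up to at least $\beta$ around each fermion loop, and $\hat v$ is summable.

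\begin{lemma}\label{lem:UV}
Fix $\varepsilon$ and $R$. For $\|v\|$ small, the effective interaction $V^{\rm eff}$ produced from $V^{\rm bare}$ by $g_{\rm uv}+g_{\rm mid}$ exists as a norm limit for $N_0\to\infty$. It is analytic in $(a,z,v)$ and satisfies $\|V^{\rm eff}\|_R\le C\|v\|$. This holds both on $\R^2$ and on the torus. The interaction on the torus differs from the periodization of the one on $\R^2$ by $o(1)$ in norm, as $L\to\infty$.
\end{lemma}

\begin{proof}
By parabolic scaling, $g_j$ satisfies Lemma \ref{lem:step} with $\kappa_j=C2^{j/2}$ and $\alpha_j/\kappa_j^2\le C8^{-j}$. Let $R_j=B\kappa_j$ with $B\ge20$. Then
\[
R_{j-1}+3\kappa_j\le R_j,\qquad\big((R_{j-1}+\kappa_j)/R_j\big)^4\le\tfrac13 .
\]
Let $V^{j,n}$ be the part of order $n$ in $v$ of the interaction obtained by integrating the scales above $j$.

Each ultraviolet line points strictly forward in time, by at most $1$. Hence a graph with at most three instantaneous vertices has no directed cycle, on $\R^2$ or for $\beta>3$. It thus has a vertex whose two $\psi^-$ legs are external, and a vertex whose two $\psi^+$ legs are external. Therefore $V^{j,1}=V^{\rm bare}$, and all kernels of $V^{j,2}$ and $V^{j,3}$ have at least four legs.

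Set
\[
b_j=\sum_{n\ge2}2^{(n-3)(j+1)}\|V^{j,n}\|_{R_j}.
\]
The analogous term with $n=1$ is at most $C\|v\|$. In passing from $j$ to $j-1$, the linear part of \eqref{eq:eff} multiplies the $n$-th term by at most $2^{3-n}/3$ if $n=2,3$, and by at most $2^{3-n}$ if $n\ge4$. In a truncated expectation of $p$ terms of total order $n$, the power of $2^j$ is $(n-3)-3(p-1)+(3p-n)=0$. Hence
\[
b_{j-1}\le\tfrac23b_j+C(\|v\|+b_j)^2,\qquad b_{N_0}=0,
\]
and $b_j\le C\|v\|^2$ for small $v$. The same estimates show that the difference of two such sequences of interactions contracts by $\frac34$ at each step. So the limit $N_0\to\infty$ is reached geometrically, uniformly in the volume. Take $B$ large and apply Lemma \ref{lem:step} to $g_{\rm mid}$. The last claim follows from Lemma \ref{lem:step} at fixed $N_0$.
\end{proof}

We now move $r_\omega$ from the infrared propagator to the interaction. This replaces $Z_0$ by
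\begin{equation}\label{eq:Z1}
Z_1=Z_0\prod_{k,\omega}\frac{D_\omega(k)}{D_\omega(k)+\chi_\varepsilon(k)r_\omega(k)}.
\end{equation}
By our choice of $L$, here $k_1\in(2\pi/L)(\Z+\frac12)$, so $D_\omega(k)\ne0$ for every $\vartheta$. After rescaling by $\varepsilon$, we are left with two fields $\psi_\omega$ with propagators $\chi/D_\omega$. On $\R^2$, and without the constant term, their interaction is
\begin{equation}\label{eq:V0}
\begin{split}
V^{(0)}(\psi)={}&\sum_\omega\int\frac{d^2k}{(2\pi)^2}\,\tilde\chi(k)^2\Big(a+(z-1)\omega k_1+\frac{\varepsilon z}2k_1^2\Big)\hat\psi^+_{k,\omega}\hat\psi^-_{k,\omega}\\
&+V^{\rm eff}\Big(\sum_\omega e^{\mp i\omega x_1}\varepsilon^{1/2}(\tilde\chi\psi^\pm_\omega)(\varepsilon x)\Big).
\end{split}
\end{equation}
The Fourier multiplier $\tilde\chi$ can be inserted freely, since it equals $1$ on the support of $\chi$.

\subsection{The renormalization group map}

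For $q\ge10$, let $\fB_q$ be the Banach space, with norm $\|\cdot\|_8$, of the interactions of $\psi_+,\psi_-$ on $\R^2$ that satisfy the following conditions.
\begin{itemize}
\item There is no constant term, and each kernel is supported on $|k|\le3$ in the momentum of each leg.
\item They are invariant under global phase rotations, under the reflection $(x_1,\omega)\mapsto(-x_1,-\omega)$, and under $\psi^\pm_\omega(x)\mapsto e^{\mp iq\omega b_1}\psi^\pm_\omega(x+b)$ for all $b\in\R^2$.
\end{itemize}
Then $V^{(0)}\in\fB_{1/\varepsilon}$. A monomial that does not conserve the charge of each chirality transfers a momentum at least $2q$, so it has more than four legs. The quadratic kernel of $V\in\fB_q$ is therefore diagonal in $\omega$, and it has the form
\[
\hat V_{2,\omega}(k)=\nu+\zeta D_\omega(k)+\delta\,\omega k_1+O(|k|^2).
\]
At zero momenta the quartic part reduces to $l\int\psi^+_+\psi^-_+\psi^+_-\psi^-_-$. Let $F_\nu,F_\zeta,F_\delta,F_l$ be the corresponding four local monomials, with a factor $\tilde\chi$ on each leg. The \emph{localization} is the bounded projection
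\[
\fL V=\nu F_\nu+\zeta F_\zeta+\delta F_\delta+lF_l .
\]

Let $\gamma\ge4$. One RG step $V\mapsto\mathsf R(V)$ consists of the usual three operations \cite{BGPS,BM}.
\begin{enumerate}
\item Move $\zeta F_\zeta$ to the Gaussian measure and normalize the field. This produces the factor $\prod_{k,\omega}(1+\zeta\chi(k))$ and the interaction $(V-\zeta F_\zeta)(\psi/\sqrt{1+\zeta})$.
\item Apply \eqref{eq:eff} with the propagator
\[
\hat g_\zeta(k)=\frac{(1+\zeta)\big(\chi(k)-\chi(\gamma k)\big)}{(1+\zeta\chi(k))D_\omega(k)},
\]
and set the constant term aside. The remaining field has propagator $\chi(\gamma k)/D_\omega(k)$.
\item Restore the propagator $\chi/D_\omega$ by the rescaling $(\mathsf SV)(\psi)=V\big(\gamma^{-1/2}(\tilde\chi\psi)(\cdot/\gamma)\big)$.
\end{enumerate}
We write $V=X+Y$, with $X=\nu F_\nu+\delta F_\delta+lF_l$.

\begin{lemma}\label{lem:RG}
For $\gamma$ large, $\mathsf R$ is a bounded analytic map from a ball around $0$ in $\fB_q$ to $\fB_{\gamma q}$, with $\mathsf R(0)=0$. Its derivative at $0$ is
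\begin{equation}\label{eq:lin}
(X,Y)\mapsto(\mathsf AX+\mathsf BY,\ \mathsf CY),\qquad\mathsf A=\operatorname{diag}(\gamma,1,1),
\end{equation}
where $\mathsf B$ is bounded and $\|\mathsf C\|\le\frac14$ in an equivalent norm. If $Y$ is quadratic, so is $\mathsf CY$, and $\mathsf BY=0$. All constants are independent of $q$.
\end{lemma}

\begin{proof}
Let $\Xi$ be the inverse Fourier transform of $\tilde\chi$. The kernel of $\mathsf SV_m$ at $(y^1,\dots,y^m)$ is
\[
\gamma^{-m/2}\int V_m(dx^1\cdots dx^m)\prod_i\Xi(x^i/\gamma-y^i).
\]
Hence $\|\mathsf SV_m\|\le C^m\gamma^{2-m/2}\|V_m\|$, with $C$ independent of $\gamma$. Suppose that $\fL V=0$. For $m=4$ we may subtract from the product its value with all $x^i$ replaced by $x^1$. For $m=2$ we may subtract its first order Taylor polynomial in $(x^2-x^1)/\gamma$. Thanks to the weight in the norm, this gains a factor $C\gamma^{-1}$ and $C\gamma^{-2}$, respectively. For $\gamma$ large we obtain
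\begin{equation}\label{eq:S}
\|\mathsf SV\|_8\le C\gamma\|V\|_1,\qquad\|\mathsf S(1-\fL)V\|_8\le C\gamma^{-1}\|V\|_1 .
\end{equation}
Moreover, $\mathsf S$ commutes with $\fL$, multiplies $F_\nu$ by $\gamma$, and fixes $F_\zeta,F_\delta,F_l$.

For $|\zeta|\le\frac13$, the propagator $g_\zeta$ satisfies Lemma \ref{lem:step} with $\kappa=1$ and an $\alpha$ depending on $\gamma$. The three operations take the radius of the norm from $8$ to $4$, from $4$ to $1$, and from $1$ to $8$. This proves analyticity and boundedness.

The derivative at $0$ is $V\mapsto\mathsf S\,\mathbb E_{g_\zeta}\big|_{\zeta=0}(V-\zeta(V)F_\zeta)$. The propagator is odd, so its expectation fixes the local monomials up to constants. This gives the form \eqref{eq:lin}, with $\mathsf CF_\zeta=0$. Use the norm $\|(1-\fL)Y\|_8+c|\zeta(Y)|$, with $c$ small. Then \eqref{eq:S} gives $\|\mathsf C\|\le C\gamma^{-1}+Cc\le\frac14$. On quadratic interactions the expectation is the identity up to constants, which proves the statement about them.
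\end{proof}

From now on $\gamma$ is fixed, and we use the equivalent norm.

\section{The reference model}\label{sec:ref}

\subsection{A complex line of fixed points}

The reference model has propagators $\chi/D_\omega$ and interaction $l_0\int\psi^+_+\psi^-_+\psi^+_-\psi^-_-$. We use the following result, known as the vanishing of the beta function. It is needed only for real $l_0$.

\begin{theorem}[Benfatto--Mastropietro \cite{BM}]\label{thm:BM}
For fixed $\gamma$ and $\chi$ there are $\bar l,C>0$ such that the following holds. If $l_0$ is real and $|l_0|<\bar l$, the running quartic couplings of the reference model in infinite volume differ from $l_0$ by at most $Cl_0^2$, on all scales.
\end{theorem}

The multiscale integration of \cite[Section 2]{BM} is the iteration of $\mathsf R$. Our factors $\tilde\chi$ have no effect on it, since they equal $1$ on all momenta integrated later. The running coupling on scale $-n$ is $l/(1+\zeta)^2$, evaluated on $\mathsf R^n(l_0F_l)$.

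Let $\fB^{\rm ref}\subset\bigcap_q\fB_q$ consist of the interactions that conserve the charge of each chirality and are invariant under Euclidean rotations. Rotations act on $\psi_\omega^\pm$ with the phase that preserves $\chi/D_\omega$. This closed subspace contains $F_l$ and is preserved by $\mathsf R$, and $\nu=\delta=0$ on it. By Theorem \ref{thm:BM}, Lemma \ref{lem:RG} and induction, the orbit of $l_0F_l$ satisfies
\begin{equation}\label{eq:orbit}
l_n=l_0+O(l_0^2),\qquad\|Y_n\|=O(l_0^2),\qquad\text{uniformly in }n.
\end{equation}

\begin{proposition}\label{prop:line}
There is an analytic curve $V_*(s)=sF_l+O(s^2)$ in $\fB^{\rm ref}$, defined for small complex $s$, such that $\mathsf R(V_*(s))=V_*(s)$.
\end{proposition}

\begin{proof}
On $\fB^{\rm ref}$, regard $\mathsf B$ as scalar valued and use the coordinate $s=l+\mathsf B(1-\mathsf C)^{-1}Y$. The map becomes
\[
(s,Y)\mapsto\big(s+G_1(s,Y),\ \mathsf CY+G_2(s,Y)\big),
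\]
where $G_1,G_2$ vanish to second order at $0$. The equation $Y=\mathsf CY+G_2(s,Y)$ has an analytic solution $Y_*(s)=O(s^2)$. We have to show that $G_1(s,Y_*(s))$ vanishes identically.

Suppose instead that it equals $cs^m(1+O(s))$, with $c\ne0$. Along the orbit \eqref{eq:orbit}, put $d_n=\|Y_n-Y_*(s_n)\|$. Then
\[
|s_{n+1}-s_n-cl_0^m|\le C|l_0|^{m+1}+C|l_0|d_n,\qquad d_{n+1}\le\tfrac13d_n+C|l_0|\,|s_{n+1}-s_n|.
\]
For small $l_0\ne0$ this gives $d_{n+1}\le\frac12d_n+C|l_0|^{m+1}$. Hence $s_{n+1}-s_n=cl_0^m(1+O(l_0))$ for all large $n$. So $s_n$ is unbounded, which contradicts \eqref{eq:orbit}.
\end{proof}

\subsection{Choice of the counterterms}\label{sec:counter}

\begin{proposition}\label{prop:counter}
Given $\delta_0>0$, there are $\varepsilon>0$, a ball $\mathcal U\subset\mathcal W$ centred at $0$, and bounded analytic functions $z(v),\mu_*(v)$ on $\mathcal U$ with the following properties. They are real for real $v$, and they equal $1,\frac12$ at $v=0$. For these values of $z$ and $\mu$, the interactions $V^{(n)}=\mathsf R^n(V^{(0)})$ satisfy $\|V^{(n)}\|\le\delta_0$ for all $n\ge0$.
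\end{proposition}

\begin{proof}
For small $V\in\fB_q$, consider the equations
\begin{equation}\label{eq:shoot}
V+\nu'F_\nu+\delta'F_\delta=V_*(s)+W_0,\qquad W_{n+1}=\mathsf R(V_*(s)+W_n)-V_*(s).
\end{equation}
The unknowns are $\nu',\delta',s\in\mathbb C$ and a sequence $W_n\in\fB_{\gamma^nq}$, with norm $\sup_n2^n\|W_n\|$. By Proposition \ref{prop:line}, the last right-hand side is $O(\|W_n\|)$. Thus \eqref{eq:shoot} is an analytic equation in this Banach space.

Its linearization at the origin is invertible. Indeed, given inhomogeneous terms $U_n$, the components $Y_n$ are obtained by forward recursion from the first equation, using $\|\mathsf C\|\le\frac14$. Since $\|\mathsf A^{-1}\|\le1$, the only decaying solution for the other components is
\[
X_n=-\sum_{j\ge n}\mathsf A^{n-j-1}\big(\mathsf BY_j+U_j^X\big).
\]
The $X$ component of the first equation then determines $\nu',\delta',s$. By the implicit function theorem, \eqref{eq:shoot} has a unique small solution, analytic in $V$, with bounds independent of $q$. Write $\Theta(V)=(\nu',\delta')$. If $\Theta(V)=0$, the whole orbit of $V$ is $O(\|V\|)$.

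It remains to solve $\Theta(V^{(0)})=0$ for $(a,z)$. At $v=0$, the interaction \eqref{eq:V0} is quadratic. On quadratic interactions, Lemma \ref{lem:RG} gives $D\Theta(0)V=-(\nu(V),\delta(V))$. Hence the Jacobian of $\Theta(V^{(0)})$ with respect to $(a,z)$, at $(a,z,v)=(0,1,0)$, is $-1+O(\varepsilon)$.

At that point $\fL V^{(0)}=0$ and $\|V^{(0)}\|=O(\varepsilon)$. Since $\hat g_\zeta$ vanishes near $k=0$, the map $\mathsf R$ preserves the class of small quadratic interactions with $\fL V=0$, and it contracts their norm by $\frac12$. By uniqueness, $\Theta(V^{(0)})=0$ there. Fix $\varepsilon$ small, and apply Lemma \ref{lem:UV} and the implicit function theorem.

Finally, consider complex conjugation of the position space kernels, combined with $\omega\mapsto-\omega$. This operation commutes with $\mathsf R$, fixes the four local monomials, and acts on $V^{(0)}$ by conjugating $(a,z,v)$. Reality follows from uniqueness.
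\end{proof}

\subsection{Proof of Proposition \ref{prop:stab}}\label{sec:proofstab}

Take $z=z(v)$ and $\mu=\mu_*(v)$, with $\delta_0$ small. We first show that there is a bounded analytic function $f(v)$, real for real $v$, such that
\begin{equation}\label{eq:Gbound}
|G|\le L^{7N}\exp\big(\beta L(\operatorname{Re}f(v)+o(1))\big).
\end{equation}
The bound is uniform in $\vartheta$, in $N\le AL$, in the momenta, and in $v$ in compact sets. We then define $\Pi_*=f/z$.

\paragraph{The normalization.} Differentiate \eqref{eq:Z1} with respect to $z$ and $\mu$. Since $g_{\rm uv}$ vanishes at time $0^-$ and the infrared parts cancel,
\[
d\log Z_1=\sum_k\hat g_{\rm mid}(k)\,dE(k_1).
\]
This is $\beta L$ times a Riemann sum of a Schwartz function. At $(z,\mu)=(1,\frac12)$ we have $\log|Z_0|\le\beta L/3\pi+o(\beta L)$, with equality for $\vartheta=0$. At the same point, the logarithm of the product in \eqref{eq:Z1} is $\beta L$ times a Riemann sum of a continuous function of compact support. Hence
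\[
|Z_1|\le\exp\big(\beta L(\operatorname{Re}f_{\rm free}(z,\mu)+o(1))\big),
\]
with equality for $\vartheta=0$. Here $f_{\rm free}$ is analytic, and real for real arguments.

\paragraph{The iteration in finite volume.} In \eqref{eq:grass}, integrate the field with propagator $g'=g_{\rm uv}+g_{\rm mid}$. Completing the square produces $V^{\rm eff}(\psi+g'\varphi)$, the constant $(\varphi^+,g'\varphi^-)$, and the source terms of the infrared field. We have $\|g'\varphi\|_\infty\le CNL^{-4}$. In the remaining source terms, $\delta(x_0)$ is smoothed by $\tilde\chi$. All terms containing $\eta$ therefore have norm $o(1)$. By Lemma \ref{lem:UV}, the resulting interaction on the torus is the periodization of $V^{(0)}$, up to a constant and to $o(1)$ in norm.

What remains is a finite dimensional Grassmann integral, analytic in $(a,z,v)$. The identity between Taylor series is thus an identity between functions. By continuity it also holds where $Z_0=0$.

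Fix $n$, and perform $n$ RG steps on the torus. In step $j$ we use the number $\zeta(V^{(j)})$ of the infinite volume orbit. These steps are exact identities. By Lemma \ref{lem:step} and the bound on $\|\mathsf SV_m\|$, each of them is Lipschitz uniformly in $L$, and commutes with periodization up to $o(1)$. We obtain
\begin{equation}\label{eq:nsteps}
\mathcal G=Z_1\,e^{\beta L(f_n(v)+o(1))}\int P_{\chi/D}(d\psi)\,e^{-V_L^{(n)}(\psi)},\qquad\|V_L^{(n)}\|_8\le C\delta_0+o(1).
\end{equation}
The last integral is on a torus of volume $\varepsilon^2\gamma^{-2n}\beta L$. The function $f_n$ collects the constants per unit volume produced on $\R^2$. By Proposition \ref{prop:counter} it is analytic, it is real for real $v$, and $|f_{n+1}-f_n|\le C\gamma^{-2n}$. All errors are uniform on compact sets of $v$, by equicontinuity.

Since $|k_1|\ge\pi/L$ before rescaling and $\beta\gg\log L$, the Riemann sum of $\chi/|D_\omega|$ on the last torus is less than $1$ for large $L$. By the Gram--Hadamard inequality, the integral in \eqref{eq:nsteps} has norm at most $\exp(C\gamma^{-2n}\beta L)$. Letting $L\to\infty$ and then $n\to\infty$ proves \eqref{eq:Gbound}, with $f=f_{\rm free}+\lim f_n$.

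For $v=0$, $N=0$ and $\vartheta=0$, the last integral equals $\prod_{k,\omega}(1+\chi\hat V^{(n)}_{2,\omega}/D_\omega)$, with $|\hat V^{(n)}_{2,\omega}|\le|D_\omega|/2$. The estimates are then two-sided, so $f(0)=1/3\pi$.

\paragraph{Proof of (a).} Integrating $e^{-i\vartheta N}G$ over $\vartheta$ projects on $N$ particles. So \eqref{eq:Gbound} also bounds the matrix elements of $e^{-\beta z(\cH[v]-\mu\cN)}$ between Slater determinants of $N$ plane waves. In terms of Fourier coefficients on $((2\pi/L)\Z)^N$, it bounds the norm from $\ell^1$ to $\ell^\infty$ on antisymmetric functions.

Let $t=L^{-2}$. We claim that $e^{-tz\cH[v]}$ maps $\ell^2$ to $\ell^1$, and $\ell^\infty$ to $\ell^2$, with norm at most $C(CL)^N$. Write $\cV[v]=\sum_Q\hat\cV(Q)e^{iQ\cdot x}$, where $\sum_Q|\hat\cV(Q)|\le CN^2$. The Dyson series is a superposition, of total weight $e^{CtN^2}\le C$, of shifts composed with multipliers. Each multiplier has modulus at most
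\[
\exp\Big(-\frac14\int_0^t|q+Q(s)|^2ds\Big)\le e^{-t|q+\bar Q|^2/4},
\]
where $Q(s)$ is the accumulated shift and $\bar Q$ is its time average. The $\ell^2$ norm of this function of $q$ is at most $(CL)^N$, which proves the claim.

Now write $L^{1/24}=t+\beta+t$ and compose the three bounds. The factors $L^{CN}$ are $e^{o(\beta L)}$, and (a) follows.

\paragraph{Proof of (b).} Let $v$ be real, and set $u_L(\xi)=(\beta L)^{-1}\log|\Tr e^{-\beta K_*(\xi v)}|$. This function is subharmonic in a disc of radius greater than $1$. By \eqref{eq:Gbound}, $u_L\le o(1)$ there, and $u_L(0)\to0$.

For real $\xi$, \eqref{eq:pauli} gives $\Tr e^{-K_*(\xi v)}\le e^{CL}$. Hence
\[
u_L(\xi)=-L^{-1}\inf\operatorname{spec}K_*(\xi v)+o(1),
\]
and the main term is Lipschitz in $\xi$, uniformly in $L$. Suppose that $u_L(1)\le-2c<0$ along a subsequence. Then $u_L\le-c$ on a fixed real interval ending at $1$. The two constants theorem gives $\limsup u_L(0)<0$ along that subsequence, a contradiction. So $u_L(1)\to0$. The Lipschitz bound in $v$ gives uniformity on compact sets. \qed

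\section{Proof of Main Theorem}\label{sec:final}

The equation of state was obtained in \eqref{eq:eos}. We prove the other two parts.

\subsection{The relative energy inequality}

Divide $\T$ into $J$ equal arcs $I$. On each arc, approximate smooth profiles $\rho,u$ by constants $\rho_I,u_I$, taken from a fixed finite grid of mesh $1/J$. Approximate a smooth $f$ by one of its values $f_I$. In an admissible state,
\begin{equation}\label{eq:freeze}
\begin{split}
\langle\cK_{\rho,u}(f)\rangle&=\sum_If_I\langle\cK_{\rho_I,u_I}(1_I)\rangle+O(L/J),\\
\langle\cR_\rho(f)\rangle&=\sum_If_I\langle\cR_{\rho_I}(1_I)\rangle+O(L/J).
\end{split}
\end{equation}
Apply Proposition \ref{prop:stress}, and let $L\to\infty$ and then $J\to\infty$. We obtain
\begin{equation}\label{eq:profile}
\begin{gathered}
\langle\cK_{\rho,u}\rangle\ge-o(L),\qquad|\langle\cK_{\rho,u}(f)\rangle|\le\|f\|_\infty\langle\cK_{\rho,u}\rangle+o(L),\\
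|\langle\cR_\rho(f)\rangle|\le C_1\|f\|_\infty\langle\cK_{\rho,u}\rangle+o(L).
\end{gathered}
\end{equation}
These bounds are uniform for $(\rho,u,f)$ in bounded subsets of $C^1$, with $\rho_-\le\rho\le\rho_+$. The first one is the lower bound in \eqref{eq:gron}.

Write $u'=\partial_yu_t$. The Euler equations give
\begin{gather*}
\partial_tu=-uu'-\partial_y\mu(\rho)-\partial_y\Phi,\qquad\partial_t\mu(\rho)=-u\,\partial_y\mu(\rho)-P'(\rho)u',\\
\frac d{dt}\int P(\rho)=\int\big(P(\rho)-\rho P'(\rho)\big)u' .
\end{gather*}
Combining them with \eqref{eq:cons}, we find
\begin{align*}
L\frac{d\cE_L}{dt}&=-\big\langle2e(u')+\cQ(u')-2j(uu')+n\big((u^2-P')u'\big)\big\rangle_t+L\int(P-\rho P')u'+O(1)\\
&=-\big\langle2\cK_{\rho,u}(u')+\cQ(u')+n\big((2\mu-P')u'\big)\big\rangle_t-L\int(\rho P'-3P)u'+O(1).
\end{align*}
Integrate in time. Replacing $\langle\cQ(u')\rangle_t$ by the average of $\langle\cQ(u')\rangle_{t+s/L}$ over $s\in[0,T]$ changes the integral by $O(T)$. By Lemma \ref{lem:drive}, we may then replace $\langle\cQ(u')\rangle_{t+s/L}$ by $\langle\tau_s(\cQ(u'))\rangle_t$, with error $o(L)$. Recalling \eqref{eq:R} and using \eqref{eq:profile},
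\begin{align*}
\cE_L(t)-\cE_L(0)&=-\frac1L\int_0^t\big\langle2\cK_{\rho,u}(u')+\cR_\rho(u')\big\rangle_{t'}\,dt'+o(1)\\
&\le(2+C_1)\|\partial_yu\|_\infty\int_0^t\cE_L(t')\,dt'+o(1).
\end{align*}
Gronwall's lemma proves \eqref{eq:gron}, with $C_0=2+C_1$.

\subsection{Convergence of the densities}

Assume that $\cE_L(0)\to0$, so that $\cE_L(t)\to0$ uniformly in $t$. For small real $\delta$, define $\rho^\delta$ by $\mu(\rho^\delta)=\mu(\rho_t)+\delta f$. The first bound in \eqref{eq:profile}, applied to $(\rho^\delta,u_t)$ and to $(\rho_t,u_t+\delta f)$, gives
\[
\delta\Big(\frac{\langle n(f)\rangle_t}L-\int f\rho_t\Big)\le C\delta^2+o(1),\qquad\delta\,\frac{\langle j(f)-n(u_tf)\rangle_t}L\le C\delta^2+o(1).
\]
Letting $\delta\to0^\pm$ after $L\to\infty$ proves the first two limits in \eqref{eq:conv}. The third follows from them and from $\langle\cK_{\rho_t,u_t}(f)\rangle_t=o(L)$.

It remains to check that the ground states of $\cK_{\rho_0,u_0}$ satisfy $\cE_L(0)\to0$. They are admissible by \eqref{eq:pauli}, so we only need a trial state. For each arc $I$, take a ground state of $\cH-\mu(\rho_I)\cN$, average it over translations, and boost it to the velocity $u_I+O(1/L)$. In this state $\langle\cK_{\rho_I,u_I}(1_I)\rangle=o(L)$. Localize it to $LI$ as in the proof of Proposition \ref{prop:stress}, and take the product over the arcs. By the computation leading to \eqref{eq:tile} and by \eqref{eq:freeze}, the product state satisfies $\langle\cK_{\rho_0,u_0}\rangle\le CL/J+o(L)$. Since $J$ is arbitrary, the proof of Theorem \ref{thm:main} is complete. \qed

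\appendix

\section{Locality of the real time dynamics}\label{app:loc}

Recall that $T=L^{1/12}$ and $\ell=L^{19/20}$. We call $\psi$ a \emph{low energy vector} if it is a unit vector with $N\le AL$ particles in the spectral subspace $\{\cH\le KL\}$, with $K$ fixed. This class is preserved by $e^{-is\cH}$. An admissible state is within trace distance $CK^{-1/2}$ of a mixture of such vectors.

\begin{lemma}\label{lem:ell}
For every $m$, low energy vectors satisfy $\|\nabla^m\psi\|\le C_mL^{m/2}$, where $\nabla^m\psi$ is the tensor of all derivatives of order $m$ in the $N$ variables.
\end{lemma}

\begin{proof}
Let $b_m$ be the supremum of $\|\nabla^m\psi\|$. Each component of $\nabla^m\psi$ is antisymmetric in all but $m$ variables, so the bound $\cH\ge\cT/2-C_mL$ applies to it. The vector $\cH\psi$ lies in the same spectral subspace and has norm at most $CL$. For $k\ge1$, the Euclidean norm of $\nabla^k\cV[\lambda w]$ is at most $C_kN^{3/2}$. Commuting $\cH$ through $\nabla^m$ in $\langle\nabla^m\psi,\cH\nabla^m\psi\rangle$, we get
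\[
b_{m+1}^2\le C_m\Big(Lb_m^2+L^{3/2}b_m\sum_{k<m}b_k\Big).
\]
The claim follows by induction.
\end{proof}

The next two lemmas compare expectations of $\cQ(f)/L$ in two admissible states. This observable has bounded second moment. It therefore suffices to compare the expectations of $e^{i\xi\cQ(f)/L}$, for each fixed real $\xi$. The latter operator is bounded, so approximations need only be checked on low energy vectors.

\begin{lemma}[Finite propagation]\label{lem:LR}
Let $f$ be real, and suppose that $f(\cdot/L)$ and each of its derivatives are bounded uniformly in $L$. Let two admissible states agree on the observables localized within distance $\ell$ of the support of $f(\cdot/L)$. Then their expectations of $\tau_s(\cQ(f))$ differ by $o(L)$, uniformly in $0\le s\le T$.
\end{lemma}

\begin{proof}
\emph{Momentum cutoff.} Let $\sigma$ be the Fourier transform of a real, even $C_c^\infty$ function, with $\sigma(k)=1+O(k^{100})$. Put $M=L^{5/9}$, $\sigma_M=\sigma(p/M)$ and $\mathfrak e(p)=\sigma_M^2p^2/2$. Define $\cH^M$ and $\cQ^M$ from $\cH$ and $\cQ(f)$ as follows. Replace $p_j^2/2$ by $\mathfrak e(p_j)$, and multiply each pair term on both sides by $\sigma(p_i/M)\sigma(p_j/M)$.

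Suppose that $\|\partial_i^k\psi\|\le C_kL^{k/2}$ for all $i,k$. Then
\[
\|(\cH^M-\cH)\psi\|+\|(\cQ^M-\cQ(f))\psi\|\le CL^2(L^{1/2}/M)^{100}\le CL^{-3}.
\]
By Lemma \ref{lem:ell}, this applies to low energy vectors. It also applies to their products with $e^{i\xi\cQ(f)/L}$, whose derivatives in each single variable are bounded. By Duhamel's formula, we may replace $\tau_s(e^{i\xi\cQ(f)/L})$ by $e^{i\xi\cQ^M(s)/L}$, with error $o(1)$ in admissible states. Here and below, the argument $s$ denotes the evolution under $\cH^M$.

\emph{Commutator bound.} We follow the strategy of \cite{GNRS}, keeping track of $M$. Let $b_x$ annihilate $\sigma_M\delta_x$, so that $\|b_x\|\le C\sqrt M$. Then
\[
b(s)=e^{-is\mathfrak e}b-i\lambda\int_0^s\sigma_M^2e^{-i(s-s')\mathfrak e}\big[(w*b^*b)\,b\big](s')\,ds' .
\]
For $|\operatorname{Im}p|\le2$ we have $|\operatorname{Im}\mathfrak e(p)|\le CM$. Shift the momentum contour, and use Plancherel's theorem and the bound $\|\check F\|_1\le C\|F(M\cdot)\|_{H^1}$. The convolution kernels on the line then satisfy
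\[
\|e^{2|x|}(\sigma_Me^{-is\mathfrak e})^\vee\|_2\le C\sqrt Me^{CMs},\qquad\|e^{|x|}(\sigma_M^2e^{-is\mathfrak e})^\vee\|_1\le C(1+M^2s)e^{CMs}.
\]
Let $\Omega$ be the complement of the $\ell$-neighbourhood in the statement. Let $d(s)$ be the supremum of $e^{\operatorname{dist}(x,\Omega)}\|[b_x(s),B]_\pm\|$ over all $x$ and all even or odd $B$ of norm one localized in $\Omega$. Here $[\cdot,\cdot]_\pm$ is the graded commutator. By the Leibniz rule,
\[
d(s)\le C\sqrt Me^{CMs}+CM\int_0^s\big(1+M^2(s-s')\big)e^{CM(s-s')}d(s')\,ds' .
\]
After multiplication by $e^{-C'M^{3/2}s}$, with $C'$ large, the integral kernel has mass less than $\frac12$. Hence $d(s)\le C\sqrt Me^{C'M^{3/2}s}$.

Now $M^{3/2}T=L^{11/12}\ll\ell$, and $\cQ^M$ is a quartic polynomial in the $b_x,b_x^*$. So $\|[\cQ^M(s),B]\|\le e^{-\ell/2}\|B\|$ for all $B$ localized in $\Omega$, if $L$ is large. Since $\cQ^M(s)$ commutes with the total parity, the same holds, up to a factor $2$, for all $B$ in the commutant of the algebra of $\Omega^c$.

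By \cite{NSW}, an operator $O$ on a tensor product with $\|[O,1\otimes B]\|\le\delta\|B\|$ for all $B$ is within $\delta$ of an operator $O'\otimes1$. Thus $\cQ^M(s)$ is within $2e^{-\ell/2}$ of a self-adjoint operator localized in $\Omega^c$. The two states agree on the exponentials of that operator.
\end{proof}

\begin{lemma}[Removal of the external potential]\label{lem:drive}
Let $\Gamma(t)$ solve \eqref{eq:dyn}, with $\Gamma(0)$ admissible. Then
\[
\langle\cQ(f)\rangle_{t+s/L}=\langle\tau_s(\cQ(f))\rangle_t+o(L),
\]
uniformly for $0\le s\le T$, for $t$ bounded, and for $f$ in bounded subsets of $C^1(\T)$.
\end{lemma}

\begin{proof}
Let $U(s)$ be the propagator of \eqref{eq:dyn} from $t$ to $t+s/L$. Set
\[
\theta(s,x)=\int_0^s\Phi(t+s'/L,x/L)\,ds',\qquad\mathcal A=\partial_x\theta ,
\]
so that $|\partial_x^k\mathcal A|\le C_kTL^{-k-1}$. The propagator $\tilde U(s)=e^{i\sum_j\theta(s,x_j)}U(s)$ is generated by
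\[
\cH-\frac12\sum_j\{p_j,\mathcal A(s,x_j)\}+\frac12\sum_j\mathcal A(s,x_j)^2 .
\]
The last term has norm $O(T^2/L)$. The propagator $D(s)$ of the middle term applies to each particle a diffeomorphism $x\mapsto x+\varpi(x)$, with $|\partial_x^k\varpi|\le C_kT^2L^{-k-1}$.

For a low energy vector, Lemma \ref{lem:ell} gives $\sum_j\|\partial_j^2\psi\|\le\sqrt N\|\nabla^2\psi\|\le CL^{3/2}$. Together with \eqref{eq:pauli}, this yields
\[
\|(D^*\cH D-\cH)\psi\|\le CT^2L^{-1/2}.
\]
By Duhamel's formula,
\[
\|D(s)^*\tilde U(s)\psi-e^{-is\cH}\psi\|\le CT^3L^{-1/2}=CL^{-1/4}.
\]
The phase $e^{i\sum_j\theta(s,x_j)}$ commutes with $\cQ(f)$. Moreover $\|D^*\cQ(f)D-\cQ(f)\|\le CT^2L^{-2}N^2=o(L)$. This proves the lemma.
\end{proof}

\end{document}
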